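\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\sF{{\mathcal F}}
\newcommand\sH{{\mathcal H}}
\newcommand\sK{{\mathcal K}}
\newcommand\si{\sigma}
\newcommand\Ga{\Gamma}
\newcommand\wid{\operatorname{wd}}

\title{Folds, bridges, and the number of planar SAWs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-avoiding walk, connective constant, bridge, polygon, Hammersley--Welsh bound, critical exponent}
\subjclass[2010]{05C30, 60K35, 82B20}

\begin{document}

\begin{abstract}
Let $\si_n$ be the number of $n$-step self-avoiding walks from the origin of the square lattice, and let $\mu$ be the connective constant. We prove that $\si_n\le n^C\mu^n$ for some constant $C$ and all $n\ge 2$. This replaces the stretched-exponential correction in the theorem of Hammersley and Welsh, and in its later refinements, by one of the conjectured polynomial form. We prove also that the numbers of bridges and of polygons of each admissible length $n$ are at least $n^{-C}\mu^n$. The main tool is a planar unfolding operation that is injective.
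\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

A walk on the square lattice $\ZZ^2$ is a \emph{self-avoiding walk} (SAW) if its vertices are distinct. Let $\si_n$ count the $n$-step SAWs from the origin. Since $\si_{m+n}\le\si_m\si_n$, the \emph{connective constant} $\mu=\lim_n\si_n^{1/n}$ exists, and $\si_n\ge\mu^n$; see \cite{ms}. It is predicted that $\si_n\sim An^{\gamma-1}\mu^n$ with $\gamma=43/32$ (Nienhuis \cite{Nien}). The most basic part of this prediction is that the exponent is finite.

\begin{question}
Is $\si_n/\mu^n$ bounded above by a power of $n$?
\end{question}

We answer this affirmatively.

\begin{theorem}\label{thm:main}
There exists $C<\infty$ such that, on $\ZZ^2$,
\[
\mu^n\le\si_n\le n^C\mu^n,\qquad n\ge2.
\]
\end{theorem}

Let $b_n$ be the number of $n$-step bridges, and $P_n$ the number of $n$-edge polygons up to translation. For these, upper bounds of the right order are classical, and the difficulty lies with the lower bounds.

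\begin{theorem}\label{thm:bridge}
There exists $C<\infty$ such that, on $\ZZ^2$,
\[
b_n\ge n^{-C}\mu^n,\qquad P_{2n}\ge n^{-C}\mu^{2n},\qquad n\ge2.
\]
\end{theorem}

It follows that the susceptibility $\sum_n\si_nz^n$ diverges no faster than a power of $(1-\mu z)^{-1}$ as $z\uparrow1/\mu$. It follows also that two independent uniform $n$-step SAWs from the origin avoid one another with probability at least a negative power of $n$. A bound of this kind is the hypothesis under which the sampling algorithm of Randall and Sinclair \cite{RS} runs in polynomial time. Our constant $C$ is large, and we do not prove that the exponent $\gamma$ exists.

Hammersley and Welsh \cite{HW} proved in 1962 that $\log(\si_n/\mu^n)=O(n^{1/2})$. Hutchcroft \cite{Hut} improved this to $o(n^{1/2})$ using the sub-ballisticity theorem of Duminil-Copin and Hammond \cite{DH}; see \cite{APPP} for a quantitative version. Duminil-Copin, Ganguly, Hammond, and Manolescu \cite{DGHM} obtained $O(n^{1/2-\epsilon})$ for infinitely many $n$, and Lu \cite{Lu} has recently obtained $o(n^{1/3})$ for all $n$. Critical exponents have been announced for the hexagonal lattice \cite{OAI}, which has an integrable structure not known for $\ZZ^2$. The Hammersley--Welsh unfolding, together with Kesten's renewal theory of bridges \cite{Kes}, is also the basis of Grimmett's pattern theorem \cite{Gri} for graphs with a height function. We use the same two ingredients, and our purpose is to remove the loss incurred in unfolding.

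Here is an outline of the proof. A SAW is unfolded by reflecting the part that follows its highest point. The position of that point is thereby forgotten. In Section \ref{sec:unf} we show that, when two walks have the same image, planarity supplies a second image. An augmenting-path argument then makes the unfolding injective. The method fails if the walk wraps around its own future, and such wraps are opened by sideways unfoldings whose total cost is polynomial. In consequence, a half-space walk with $k$ folds may be turned into a bridge at cost $C^kn^C$ (Section \ref{sec:bridge}).

It remains to show that $k$ is typically $O(\log n)$. After a description of folds in Section \ref{sec:folds}, we cut the walk into blocks in Section \ref{sec:cut}. Each block, with $O(\log n)$ exceptions, carries a number called its key, and the keys decrease along the walk in two interleaved sequences. We show in Section \ref{sec:block} that the keys are dominated by independent samples from a measure with total mass $O(\log n)$. Therefore $m$ blocks have total weight at most $(C\log n)^m/m!$, and the sum of this over $m$ is a power of $n$.

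The closest earlier work is that of Lu \cite{Lu}, who uses the left--right order of adjacent branches, cuts at renewal levels near the folds, and a factorial gain from the decreasing spans. All three ideas appear here, with the injective unfolding in place of the estimate in \cite{Lu} for the probability of keeping order. Our reflections are among the pivot moves of \cite{MSo}, and the double reflection of Section \ref{sec:unf} is the inverse of the unfolding of zigzags in \cite{DH}.

\section{Preliminaries}\label{sec:not}

A \emph{walk} is a sequence $w=(w_0,\dots,w_n)$ of vertices $w_t=(x_t,y_t)$ of $\ZZ^2$, of which consecutive members are neighbours. Translates are identified, so that a walk may be viewed as a sequence of steps. We write $|w|=n$ and $w[s,t]=(w_s,\dots,w_t)$. The second coordinate $y(p)$ of a vertex $p$ is its \emph{height}. The \emph{width} of $w$ is $\wid(w)=1+\max_tx_t-\min_tx_t$. The \emph{weight} of $w$ is $\mu^{-|w|}$, and the weight $\|\sF\|$ of a set $\sF$ of walks is the sum of the weights of its members. The letter $C$ denotes an absolute constant whose value may change between appearances.

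Planarity enters through the following fact. Let $K$ be a polygonal curve, not necessarily simple, that begins and ends with a ray. If two points are joined by a path avoiding $K$, then any path between them that meets $K$ transversally crosses it an even number of times.

A SAW $w$ is a \emph{half-space walk} if $y_t>y_0$ for $t\ge1$, and a \emph{bridge} if in addition $y_t\le y_n$ for all $t$. The $0$-step walk is allowed. The \emph{span} of a bridge is $y_n-y_0$. Heights on a bridge are measured from $y_0$, and we use the same terms for bridges that have been reflected so as to point downwards. Let $H_n$ be the number of $n$-step half-space walks. On splitting a SAW at its last lowest vertex, we have as usual that
\begin{equation}\label{eq:split}
\si_n\le\sum_{m=0}^nH_{n-m}H_{m+1}.
\end{equation}

A \emph{cut-point} of a bridge is a vertex that divides it into two bridges. An integer $y\ge0$ less than the span is the height of a cut-point if and only if exactly one edge crosses the level $y+\frac12$. A non-trivial bridge is \emph{prime} if its only cut-points are its endvertices. Every bridge is a concatenation of prime bridges in a unique way.

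Let $\lambda(h)$ and $\beta(h)$ be the total weights of the prime bridges and of all bridges, respectively, with span $h$. Set
\[
\bar\lambda(h)=\sum_{j>h}\lambda(j),\qquad U(h)=\sum_{0\le j\le h}\beta(j).
\]
Kesten \cite{Kes} proved that $\sum_h\lambda(h)=1$ (see also \cite[Sect.\ 4.2]{ms}). Thus $\beta$ is a renewal sequence, with $\beta(0)=1$ and $\beta(h)\le1$. By considering the last renewal in $[0,h]$, and the first renewal in $[m,m+h]$,
\begin{gather}
\sum_{y=0}^h\beta(y)\bar\lambda(h-y)=1,\qquad U(h)\bar\lambda(h)\le1,\label{eq:ren1}\\
\sum_{y=m}^{m+h}\beta(y)\le U(h),\qquad U(rh)\le rU(h)\quad\text{for } r=1,2,\dots.\label{eq:ren2}
\end{gather}
No further regularity of $U$ will be needed.

Let $A\ge0$ and $\rho\ge1$ be integers. For a bridge $\xi$ with span exceeding $A$, let
\[
f_{A,\rho}(\xi)=\min\{1,D/\rho\},
\]
where $D$ is the least height of a cut-point that exceeds $A$. Define $f'_{A,\rho}(\xi)$ similarly, with distances measured downwards from the final vertex.

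\begin{lemma}\label{lem:ends}
Let $0\le h\le h'$. On summing over bridges with span in $(h+A+A',\,h'-\rho-\rho']$,
\[
\sum_\xi\mu^{-|\xi|}f_{A,\rho}(\xi)f'_{A',\rho'}(\xi)\le4\,\frac{U(A)U(A')}{U(\rho)U(\rho')}\,\bigl[U(h')-U(h)\bigr].
\]
\end{lemma}

\begin{proof}
Suppose first that $A=A'=0$, and let $Y$, $Y'$ be the spans of the first and last primes of $\xi$. Choose integers $1\le l\le\min\{Y,\rho\}$ and $1\le l'\le\min\{Y',\rho'\}$, and bridges $\xi_1$, $\xi_2$ with spans $z\le\rho$, $z'\le\rho'$. The concatenation $\xi_1\xi\xi_2$ has span in $(h,h']$. Together with the numbers $z+l\le2\rho$ and $z'+l'\le2\rho'$, it determines all the choices, since $z$ is the greatest height of a cut-point that is less than $z+l$, and similarly for $z'$. Hence $\rho\rho'U(\rho)U(\rho')$ times the given sum is at most $4\rho\rho'[U(h')-U(h)]$.

In general, $f_{A,\rho}(\xi)$ is at most the sum of $\min\{1,Y/\rho\}$ over the spans $Y$ of the primes that begin at height $A$ or less. Remove the bridge that precedes such a prime, and do likewise at the other end. The removed bridges contribute at most $U(A)U(A')$.
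\end{proof}

Write $U_i=U(2^i)$ and, for $i,r\ge1$,
\[
S_i=\sum_{l=0}^i\sqrt{U_lU_i},\qquad\Delta_{i,r}=U(r2^{i+2})-U(2^{i-1}),\qquad
\Lambda_i=\frac{S_i}{U_i^2}\sum_{r\ge1}2^{-r}\Delta_{i,r}.
\]

\begin{lemma}\label{lem:Lambda}
We have that $\sum_{i=1}^L\Lambda_i\le CL$ for $L\ge1$.
\end{lemma}

\begin{proof}
An integer $h$ lies in $(2^{i-1},r2^{i+2}]$ for at most $r+3$ values of $i$, and $U(h)\le4rU_i$ for these. Therefore, for $l\ge1$,
\[
\sum_{i\ge l}\frac{\Delta_{i,r}}{U_i^{3/2}}\le Cr^3\sum_{h>2^{l-1}}\frac{U(h)-U(h-1)}{U(h)^{3/2}}\le\frac{Cr^3}{\sqrt{U_l}}.
\]
Multiply by $2^{-r}\sqrt{U_l}$ and sum over $r$ and $l\le L$. The term $l=0$ of $S_i$ is no greater than the term $l=1$.
\end{proof}

\section{An injective unfolding}\label{sec:unf}

\subsection{Pivots and collisions}

For an $n$-step walk $w$, let $\pi_tw$ be obtained by reflecting $w[t,n]$ in the horizontal line through $w_t$. The \emph{pivots} $\pi_t$ are commuting involutions.

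Let $\tau=\tau(w)$ be the last time at which $w$ has maximal height. We call $w_\tau$ the \emph{summit}, $w[0,\tau]$ the \emph{rising part}, and $w[\tau,n]$ the \emph{falling part}. The \emph{rise} is $y_\tau-y_0$, the \emph{fall} is $y_\tau-y_n$, and the \emph{depth} of a vertex $p$ is $y_\tau-y(p)$.

By a \emph{family} we mean a set $\sF$ of walks of a common length $n$, each having $\tau<n$ and self-avoiding rising and falling parts. For each member, $\pi_\tau w$ is a SAW. A \emph{collision} in $\sF$ is a quadruple $(w,w',s,t)$ with $w,w'\in\sF$ and $s<t$, such that $w'=\pi_s\pi_tw$, the walk $w[0,s]$ is the rising part of some member of $\sF$, and $w[t,n]$ is the falling part of some member of $\sF$. Thus $w$ and $w'$ differ by a reflection of the steps between times $s$ and $t$, and both summits occur during $[s,t]$.

\begin{lemma}\label{lem:match}
Suppose that $\pi_sw$ and $\pi_tw$ are SAWs for every collision $(w,w',s,t)$ in $\sF$. There exists an injection from $\sF$ into the set of SAWs, of the form $w\mapsto\pi_{t(w)}w$, where either $t(w)=\tau(w)$ or there is a collision $(w,w',s,t(w))$.
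\end{lemma}

\begin{proof}
We insert the members in decreasing order of $\tau$. Suppose an injection $\Phi$ of the required form is defined on the members already inserted, and that each $t(w)$ is the summit time of one of them. Let $w^0$ be the next member, and $s=\tau(w^0)$.

For as long as $\pi_sw^j$ lies in the range of $\Phi$, define $w^{j+1}=\Phi^{-1}(\pi_sw^j)$. The map $\Phi^{-1}\pi_s$ is injective and $w^0$ is not in its range. Hence the $w^j$ are distinct, and the sequence terminates at some $w^m$. With $t_j=t(w^j)\ge s$, we have $w^{j}=\pi_s\pi_{t_j}w^{j-1}$. It follows that $t_j>s$, that all the $w^j$ share their first $s$ steps, and that $(w^{j-1},w^j,s,t_j)$ is a collision. Therefore
\[
\pi_sw^{j}=\pi_{t_j}w^{j-1}
\]
is a permitted image for $w^{j-1}$.

Give to $w^{m-1}$ the unused image $\pi_sw^m$. This releases $\pi_sw^{m-2}$, which we give to $w^{m-3}$, and so on. If $m$ is odd, $w^0$ receives $\pi_sw^1$. If $m$ is even, the image $\pi_sw^0$ is finally unused, and we give it to $w^0$.
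\end{proof}

To \emph{unfold} a family is to apply such an injection, and $t(w)$ is called the \emph{hinge}. Note that $t(w)\ge\tau(w)$, that the hinge is the summit time of some member, and that all vertices after the hinge are lower than the vertex at the hinge.

A family is \emph{$\delta$-narrow} if the rises of its members lie in an interval of length $\delta$, or if their falls do. In a $\delta$-narrow family,
\begin{equation}\label{eq:conf}
\text{every vertex of $w[s,t]$ has depth at most $2\delta$, for every collision $(w,w',s,t)$.}
\end{equation}
Indeed, in the case of rises, neither $w$ nor $w'$ goes higher than $y_s+\delta$. Since $w[s,t]$ and $w'[s,t]$ are mirror images, each stays within $\delta$ of the level $y_s$. In the case of falls, use $y_t$ in place of $y_s$.

Hence, if $\epsilon\in[0,2\delta]$ is the depth at the hinge, the unfolding of a $\delta$-narrow family has the following effect:
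\begin{equation}\label{eq:effect}
\parbox{0.84\textwidth}{the walk is unchanged up to the hinge, it has depth at most $2\delta$ between summit and hinge, and each later vertex moves from depth $z$ to height $y_\tau+z-2\epsilon$.}
\end{equation}

\subsection{The use of planarity}

We give two conditions under which Lemma \ref{lem:match} applies. Exclude the summit from the following definitions. For a vertex $p$ of the rising part, let $N(p)$ be the number of edges of the falling part that cross the level $y(p)-\frac12$ to the right of $p$. For a vertex $q$ of the falling part, let $N(q)$ be the number of edges of the rising part that cross the level $y(q)+\frac12$ to the left of $q$.

\begin{definition}\label{def:ord}
A walk is \emph{right $\delta$-ordered} if the following hold.
\begin{enumerate}
\item[(i)] The rising and falling parts each contain a vertex of depth exceeding $2\delta$, and the summit is their only common vertex of depth at most $2\delta$.
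\item[(ii)] $N(q)$ is odd for each vertex $q$ of the falling part with depth at most $2\delta$.
\item[(iii)] $N(p)$ is odd for each \emph{exposed} vertex $p$. Here, a vertex of the rising part is exposed if it is higher than every vertex visited from the time at which the falling part first has depth exceeding $2\delta$.
\end{enumerate}
A walk is \emph{left $\delta$-ordered} if its image in a vertical mirror is right $\delta$-ordered, and \emph{$\delta$-ordered} if it is either.
\end{definition}

Conditions (ii) and (iii) involve only the edges having an endvertex of depth at most $2\delta$, and the order in which they are traversed.

Let $e(w)$ be the last time at which $x_t$ is maximal. A family is \emph{framed} if its members are SAWs with a common sequence $(x_t-x_0)$, and each satisfies $e(w)>\tau(w)$ and has $w_0$ as a lowest or a leftmost vertex.

\begin{lemma}\label{lem:exch}
The hypothesis of Lemma \ref{lem:match} holds if either
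\begin{enumerate}
\item[(a)] $\sF$ is $\delta$-narrow, and its members are all right $\delta$-ordered or all left $\delta$-ordered, or
\item[(b)] $\sF$ is framed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(w,w',s,t)$ be a collision, with $w_0=w'_0$. On interchanging $w$ and $w'$ if necessary, we may assume that $y_t\ge y_s$. Both walks are self-avoiding on $[0,t]$ and on $[s,n]$; in case (a), this holds by \eqref{eq:conf} and Definition \ref{def:ord}(i). The same is then true of $\pi_sw$ and $\pi_tw$, so that any self-intersection of these involves a time before $s$ and a time after $t$. In $\pi_tw$ the corresponding vertices have different heights, whence $\pi_tw$ is a SAW.

Suppose $\pi_sw$ is not a SAW. Then some vertex $p$ of $w[0,s-1]$ is the mirror image, in the level $y_s$, of some vertex $q$ of $w[t+1,n]$. We have $y_s\le y(q)<y_t$. The walk $w[s,t]$ crosses the level $y(q)+\frac12$ an odd number of times, and $w[0,s]$ does not cross it. Similarly, $w'[s,t]$ crosses the level $y(p)-\frac12$ an odd number of times, and $w'[t,n]$ does not cross it. Let $M$ be the number of the former crossings that lie to the right of $q$. By reflection, $M$ is also the number of the latter that lie to the right of $p$. We show that $M$ is both odd and even.

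(a) Assume that the walks are right $\delta$-ordered, and write $\tau$, $\tau'$ for their summit times. By \eqref{eq:conf}, $p$ is exposed in $w'$, so that $w'[\tau',t]$ makes an odd contribution to $M$. Add upward rays to both ends of $w'[s,\tau']$. The walk $w'[0,s-1]$ avoids this curve, and contains both $p$ and a vertex lower than the entire curve. Hence $w'[s,\tau']$ makes an even contribution, and $M$ is odd.

In the same way, $w[0,\tau]$ has an odd number of crossings to the left of $q$. The walk $w[\tau,t]$ has an even number, because $w[t+1,n]$ joins $q$ to a vertex of depth exceeding $2\delta$ while avoiding $w[\tau,t]$ and the upward rays from its ends. Thus $w[s,t]$ has an odd number of crossings to the left of $q$, and $M$ is even.

(b) Let $e$ be the common value of $e(\cdot)$ on $\sF$. Since $t$ is the summit time of a member, $e>t$. For either walk, define a curve $\gamma$ from its initial vertex as follows. If that vertex is leftmost, $\gamma$ is the leftward ray. Otherwise $\gamma$ goes down by $\frac12$ and then leftwards for ever.

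Add to $w'[s,e]$ an upward ray at its start and a rightward ray at its end. The vertex $p$ is joined to the far left, along $w'[0,s-1]$ and $\gamma$, without meeting this curve. The number of crossings of the level $y(p)-\frac12$ to the left of $p$ is therefore even, and $M$ is odd.

Next, add to $w[0,t]$ the curve $\gamma$ at its start and an upward ray at its end. The vertex $q$ is joined to the far right, along $w[t+1,n]$ and the rightward ray from $w_e$, without meeting this curve. Hence $M$ is even.
\end{proof}

\subsection{Sideways unfolding}

A \emph{sideways pivot} is a pivot in a vertical line. It alters no heights. The next lemma will be used to produce framed families. It may involve many pivots, but its cost does not depend on their number.

\begin{lemma}\label{lem:side}
Let $\sF$ be a set of $n$-step SAWs with a common sequence of heights, of which the first is least, and let $u\le v\le\tau$. Suppose that every $w\in\sF$ satisfies
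\[
e(w)\ge u,\qquad\wid(w[u,n])\le W,\qquad\wid(w[v,n])\ge W'.
\]
There exists a map on $\sF$, at most $(1+2W/W')$-to-one, that takes each $w$ to a SAW with $e\ge v$ by a sequence of sideways pivots at times in $[u,v)$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the set of all SAWs with the given heights and with $e<v$. When the two coordinates are interchanged, $\mathcal G$ becomes a framed family. It therefore has an injective sideways unfolding $\Theta$, whose hinges lie in $[e(w),v)$. Note that $e(\Theta w)\ge e(w)$. The walk $w[v,n]$ lies strictly to the left of the line of reflection, so that $\Theta$ moves the midpoint of its horizontal range to the right by at least its width.

Starting from $w\in\sF$, iterate $\Theta$ until the walk leaves $\mathcal G$, as it must. Since $\Theta$ is injective, the members of $\sF$ with a given final image lie on a single orbit. Along this orbit, the above midpoint increases by at least $W'$ at each step, relative to $x_u$. For a member of $\sF$, it lies within $W$ of $x_u$.
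\end{proof}

\section{The folds of a half-space walk}\label{sec:folds}

We recall the decomposition of \cite{HW}. For a half-space walk, let $t_0=0$, let $t_1$ be the last time of maximal height, let $t_2$ be the last time after $t_1$ of minimal height, and so on until the walk ends at some $t_k$. The \emph{branches} $\Ga_j=w[t_{j-1},t_j]$ are bridges, pointing alternately up and down, with spans $h_1>h_2>\dots>h_k$. Set $h_j=0$ for $j>k$.

Fix $n\ge2$ and $L=\lceil\log_2n\rceil$. Let $\sH_k$ be the set of half-space walks of length at most $n$ that have $k$ branches, all of span at least $64$. Our main task is to prove the following.

\begin{proposition}\label{prop:main}
We have that $\|\sH_k\|\le2^{-k}n^C$ for $k\ge0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, using Proposition \ref{prop:main}]
The branches of span less than $64$ form a final portion of a half-space walk, and the total weight of such portions is at most $\prod_{h=1}^{63}(1+\beta(h))\le2^{63}$. Hence $\sum_{m\le n}H_m\mu^{-m}\le n^C$, and the claim follows by \eqref{eq:split}.
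\end{proof}

Let $w\in\sH_k$. The \emph{scale} of $\Ga_j$ is the integer $i_j\in[6,L]$ such that $2^{i_j}\le h_j<2^{i_j+1}$. For $1\le j<k$, the vertex $w_{t_j}$ is called \emph{fold $j$}, and we set
\[
\rho_j=2^{i_{j+1}-6},\qquad g_j=h_{j+1}-h_{j+2}.
\]
When discussing fold $j$, we reflect the walk so that the fold is a maximum, and we measure depths from it. The last step of $\Ga_j$ is horizontal, and we may suppose by a further reflection that it is to the right. The least depth attained from time $t_{j+1}$ onwards is $g_j$.

Define $N(\cdot)$ with respect to the walk $\Ga_j\Ga_{j+1}$. A vertex $p$ of $\Ga_j$, other than the fold, is \emph{bad} if it has depth less than $h_{j+1}$ and $N(p)$ is even.

\begin{lemma}\label{lem:wrap}
\mbox{}
\begin{enumerate}
\item[(a)] For every vertex $q$ visited after time $t_j$, an odd number of edges of $\Ga_j$ cross the level $y(q)+\frac12$ to the left of $q$.
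\item[(b)] After visiting a bad vertex, $\Ga_j$ visits a vertex of depth exceeding $h_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Add to $\Ga_j$ a downward ray at its start and an upward ray at its end. The rest of the walk avoids this curve, and it is joined to the far right by a path that passes around the right side of the fold. The number of crossings to the right of $q$ is thus even, while the total number is odd.

(b) Add to $\Ga_{j+1}$ an upward ray at its start and a downward ray at its end. The penultimate vertex of $\Ga_j$ has $N=1$. The part of $\Ga_j$ between a bad vertex and this vertex must therefore meet the curve, and it can do so only on the downward ray.
\end{proof}

The \emph{backtrack} of an upward bridge is $\max\{y_s-y_t:s\le t\}$, and similarly for a downward bridge. We call $\Ga_j$ \emph{deep} if its backtrack exceeds $h_{j+2}$. By Lemma \ref{lem:wrap}(b),
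\begin{align}
&\text{if $\Ga_j$ is not deep, no vertex of depth less than $g_j$ is bad;}\label{eq:notdeep}\\
&\text{if $\Ga_j$ has a cut-point at depth $a\le h_{j+1}$, no vertex of smaller depth is bad.}\label{eq:aftercut}
\end{align}
Fold $j$ is called \emph{closed} if the walk $\Ga_j\Ga_{j+1}$ is $\rho_j$-ordered.

\begin{lemma}\label{lem:closed}
If $j+1<k$ and $\Ga_j$ is not deep, at least one of the folds $j$, $j+1$ is closed.
\end{lemma}

\begin{proof}
Suppose fold $j+1$ is not closed. By Lemma \ref{lem:wrap}(a), $\Ga_{j+1}$ has a vertex that is bad for that fold and lies within $2\rho_{j+1}$ of its level. Measured from fold $j$, this vertex has depth exceeding $2\rho_j$. By Lemma \ref{lem:wrap}(b), $\Ga_{j+1}$ later attains a depth less than $h_{j+1}-h_{j+2}=g_j$. Every exposed vertex of $\Ga_j\Ga_{j+1}$ has therefore depth less than $g_j$, and fold $j$ is closed by \eqref{eq:notdeep}.
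\end{proof}

\section{Cutting a walk into blocks}\label{sec:cut}

\subsection{Three types of fold}

Let $w\in\sH_k$ with $k\ge1$. For each fold $j$, choose two \emph{thresholds} $\theta_j$, $\theta'_j$ uniformly from the integers in $[\rho_j,2\rho_j)$, all choices being independent. Omitting the suffix $j$, let
\begin{itemize}
\item $a$ be the greatest depth not exceeding $\theta$ of a cut-point of $\Ga_j$,
\item $b$ be the greatest depth not exceeding $\theta'$ of a cut-point of $\Ga_{j+1}$,
\item $c$ be the greatest depth of a cut-point of $\Ga_{j+1}$ subject to $c\le b$ and $c<g$.
\end{itemize}
The \emph{type} of the fold is
\[
\text{\emph{outer} if $a\ge b$},\qquad\text{\emph{inner} if $a<c$},\qquad\text{\emph{mixed} if $c\le a<b$}.
\]
For a mixed fold, let $d$ be the least depth exceeding $a$ of a cut-point of $\Ga_{j+1}$. By the definition of $c$, we have $g\le d\le b$.

\subsection{Where to cut}

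Suppose that $1<j<k$, and that $\Ga_{j-1}$, $\Ga_j$, $\Ga_{j+1}$ have the same scale and are not deep. We call $\Ga_j$ a \emph{forward site} if fold $j-1$ is outer and fold $j$ is closed. We call it a \emph{backward site} if fold $j-1$ is closed and fold $j$ is not outer.

Any eight consecutive branches of the same scale include a deep branch or a site. To see this, number them $1,\dots,8$, and suppose that none is deep. By Lemma \ref{lem:closed}, there exists $j\in\{3,4,5\}$ such that folds $j-1$ and $j+1$ are closed: take a fold that is not closed if there is one, and $j=4$ otherwise. If fold $j$ is outer, $\Ga_{j+1}$ is a forward site, and if not, $\Ga_j$ is a backward site.

Divide the sites into four classes according to direction and to the parity of $j$, and choose a largest class. The members of this class, together with all deep branches, are called \emph{selected}. There are at least $\frac14(\frac18k-L)$ of them. If the class is forward, we \emph{cut} the fold that precedes each selected branch. If it is backward, we cut the fold that follows each selected branch. In either case we cut also every fold at which the scale changes.

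The cut folds divide the branches into groups. Each group has a single scale, and contains at most one selected branch. A group is \emph{keyed} if it is neither the first, nor one of the last two, of its scale. The number $m$ of keyed groups satisfies
\begin{equation}\label{eq:km}
k\le32m+104L.
\end{equation}

A keyed group contains exactly one selected branch. If this branch is deep, the \emph{key} is the greatest backtrack of a branch in the group. If it is a site, the key is its span. Note that a forward site is the first branch of its group, that a backward site is the last, and that in either case the fold required to be closed is not cut.

The key of the group $\Ga_j,\dots,\Ga_{j'}$ lies in $(h_{j'+2},h_j]$. Therefore the successive keys $K_1,\dots,K_m$ satisfy
\begin{equation}\label{eq:keys}
K_l>K_{l+2}.
\end{equation}

\subsection{Blocks, hooks, and links}

Near each cut fold $j$, we break the walk as follows.
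\begin{enumerate}
\item[(a)] If the fold is outer, break at the cut-point of $\Ga_j$ with depth $a$.
\item[(b)] If it is inner, break at the cut-points of $\Ga_{j+1}$ with depths $c$ and $b$. The bridge between them is a \emph{link}.
\item[(c)] If it is mixed, break at the cut-point of $\Ga_j$ with depth $a$, and at those of $\Ga_{j+1}$ with depths $d$ and $b$. The piece between the first two points is a \emph{hook}, and the bridge between the last two is a \emph{link}.
\end{enumerate}
The remaining pieces, one for each group, are the \emph{blocks}. An end of a block is \emph{free} if it is an end of the whole walk. The start of a block following an outer fold, and the end of a block preceding an inner fold, are \emph{folded}; in these cases the block contains the fold. All other ends are \emph{plain}.

The position of a plain end is decided by one threshold. If the prime bridge of the block at that end has span $Y$, then at most $\min\{Y,\rho_j\}$ values of the threshold give this position. For a block $X$, let $\phi(X)$ be the product of $\min\{1,Y/\rho_j\}$ over its plain ends.

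The \emph{plan} comprises the scales $i_1,\dots,i_k$, the cut folds and their types, the indices and kinds (deep, forward, or backward) of the selected branches, and a number $W$ for each block. This is the least power of $2$ that is at least the width of the walk from the start of the block onwards. The scales and the numbers $W$ form non-increasing sequences, so that there are at most $C^{k+L}$ plans. On averaging over the thresholds,
\begin{equation}\label{eq:avg}
\|\sH_k\|\le\sum_{\text{plans}}\ \sum_{\text{broken walks }w}\mu^{-|w|}\prod_{\text{blocks }X}\phi(X),
\end{equation}
where the second sum is over the sequences of pieces that can arise with the given plan.

Consider a block whose group has $r$ branches of scale $i$, and let $i'$ be the scale of the next group. Set
\[
\alpha=\begin{cases}1&\text{if its start is free},\\1/U_i&\text{if its start is plain},\\S_i/U_i&\text{if its start is folded},\end{cases}
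\qquad
\alpha'=\begin{cases}1&\text{if its end is free},\\1/U_{i'}&\text{if the next cut fold is outer},\\S_{i'}/U_{i'}&\text{otherwise}.\end{cases}
\]
Let $\zeta$ be the part of the walk from the start of the next block onwards; for the last block, $\zeta$ is trivial. Let $Z$ be the hook and link, if any, between $X$ and $\zeta$.

\begin{proposition}[Block estimate]\label{prop:block}
Fix a plan, a block in that plan, and $\zeta$. On summing over the possible $X$ and $Z$,
\begin{equation}\label{eq:block}
\sum_{X,Z}\mu^{-|X|-|Z|}\phi(X)\le C^r\,\frac W{\wid(\zeta)}\,\alpha\alpha'\Delta_{i,r}.
\end{equation}
If the group is keyed, and the sum is restricted to key $K$, the right side may be multiplied by $\nu(K)$. Here $\nu$ is a probability mass function that depends only on $n$, $i$, $r$, the types of the two cut folds, and the kind of the selected branch.
\end{proposition}

It is essential that $\nu$ does not depend on $\zeta$ or $W$. The proof is given in Section \ref{sec:block}.

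\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix a plan and the values of the keys. Apply Proposition \ref{prop:block} to the first block, then to the second, and so on.

The factors $W/\wid(\zeta)$ telescope, and their product is at most $C^kn$. Each cut fold contributes $S_i/U_i^2$ to the product of the $\alpha$ and $\alpha'$, where $i$ is the scale of the following block. We combine this with the factor $\Delta_{i,r}$ of that block to obtain at most $2^r\Lambda_i$. For the first block, we use $\Delta_{i,r}\le Crn$. Each scale has at most three blocks without keys, and by Lemma \ref{lem:Lambda} their factors $\Lambda_i$ have product at most $\prod_{i\le L}(1+\Lambda_i)^3\le e^{CL}$.

Let $\psi=\sum2^{-r}\Lambda_i\nu$, where the sum is over $i\le L$, $r\ge1$, and the finitely many types and kinds. By Lemma \ref{lem:Lambda}, its total mass $\Psi$ is at most $CL$. A keyed block contributes $2^r\Lambda_i\nu(K)\le4^r\psi(K)$. On summing over sequences satisfying \eqref{eq:keys},
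\[
\sum_{K_1,\dots,K_m}\prod_{l=1}^m\psi(K_l)\le\frac{\Psi^m}{\lfloor m/2\rfloor!\,\lceil m/2\rceil!}\le\frac{(2\Psi)^m}{m!}.
\]
By \eqref{eq:avg}, there is a constant $C_1\ge1$ such that
\[
\|\sH_k\|\le C_1^{k+L}\max_m\frac{(C_1L)^m}{m!},
\]
where the maximum is over $m$ satisfying \eqref{eq:km}. Hence
\[
2^k\|\sH_k\|\le(2C_1)^{105L}\sum_{m\ge0}\frac{\bigl((2C_1)^{32}C_1L\bigr)^m}{m!}\le e^{CL},
\]
as required.
\end{proof}

\section{Proof of Proposition \ref{prop:block}}\label{sec:block}

Write $\rho=2^{i-6}$ and $\rho'=2^{i'-6}\le\rho$. Partition the non-negative integers into intervals $J$, called \emph{windows}, whose lengths $\delta(J)=\max J-\min J$ satisfy $\delta(J)\le\frac1{10}\min J$, and of which boundedly many meet each range $[2^l,2^{l+1})$. One window is $\{0\}$. By \eqref{eq:ren2}, on summing over the windows that meet $[0,2\rho)$,
\begin{equation}\label{eq:windows}
\sum_JU(2\max J)\le C\sum_J\sqrt{U(\max J)U(\rho)}\le CS_i,
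\end{equation}
and similarly for $\rho'$.

\subsection{Links and hooks}\label{ssec:links}

Let fold $j$ be the cut fold that follows the block, and suppose it is not outer. The walk $\zeta$ begins at depth $b$ on $\Ga_{j+1}$, and it determines the number $\ell=b-g_j$.

Suppose the fold is inner. If $\ell<0$, the link is trivial. Otherwise, the link has span exceeding $\ell$, and it has span at most $\ell$ after the removal of its first prime. By \eqref{eq:ren1}, the possible links have total weight at most $1$.

Suppose the fold is mixed. Since $0<g_j\le d$, the span $b-d$ of the link lies in $(\ell-d,\ell]$. By \eqref{eq:ren2}, for a given hook, the possible links have total weight at most $U(d)$. We claim that, on summing over all hooks that can occur with the given $\rho'$, whatever $\zeta$ may be,
\begin{equation}\label{eq:hook}
\sum_{\text{hooks }\chi}\mu^{-|\chi|}U(d)\le CS_{i'}.
\end{equation}

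Fix the window $J$ containing $a$, and let $B=\max J$. Append to the hook any downward bridge of span at most $d$. The hook may be recovered from the result, so that the contribution of $J$ to \eqref{eq:hook} is the weight of these extended hooks. If $a=0$, they are already bridges. If $a\ge1$, they are $\delta(J)$-ordered by Lemma \ref{lem:wrap}(a) and \eqref{eq:aftercut}, and their rises lie in $J$. We unfold them, treating each length and each handedness separately.

By \eqref{eq:effect}, each image is a bridge with span in $[d,a+2d]$ that has no cut-point with height in $(2B,d)$. If $d\le4B$, its span is at most $9B$. Otherwise it comprises a bridge of span at most $2B$, a prime of span $Y\ge d/2$ with $B<Y\le6\rho'$, and a bridge of span at most $3Y$. Now $U(Y)\le2U(Y-1)\le2/\bar\lambda(Y-1)$, whence
\[
\sum_{B<Y\le6\rho'}\lambda(Y)U(3Y)\le C\sqrt{U(\rho')}\sum_{Y>B}\frac{\lambda(Y)}{\sqrt{\bar\lambda(Y-1)}}
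\le C\sqrt{U(\rho')\bar\lambda(B)}\le C\sqrt{\frac{U(\rho')}{U(B)}}.
\]
The contribution of $J$ is therefore at most $C\sqrt{U(B)U(\rho')}$, and \eqref{eq:hook} follows by \eqref{eq:windows}.

\subsection{Unfolding a block}\label{ssec:unfold}

Fix the entire continuation $\eta=Z\zeta$. If the start of the block is folded, fix the window $J$ containing the corresponding $a$. If its end is folded, fix the window $J'$ containing the corresponding $c$.

The folds to be treated are the $r-1$ interior folds, the initial fold if the start is folded and $a\ge1$, and the final fold if the end is folded. To these we assign $\delta=\rho$, $\delta=\delta(J)$, and $\delta=\delta(J')$, respectively. Reflect $X\eta$ so that the first of them is a maximum.

We treat the folds in order. When fold $j$ is reached, the following will hold.
\begin{itemize}
\item The current walk is a SAW whose summit is that fold, and its initial vertex is the lowest of its rising part.
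\item From the previous hinge onwards, if there is one, the walk is a copy of the original, possibly reflected. All earlier vertices have depth at least $60\rho$.
\end{itemize}
This is true initially. It is preserved by \eqref{eq:effect}, since each branch of the group has span at least $64\rho$. In particular, near its summit the current walk agrees with the original.

Divide the current walks into boundedly many $\delta$-narrow families of each length. For the initial fold, the rises lie in $J$. For the final fold, the falls lie in a translate of $J'$ determined by $\eta$. For an interior fold, the falls are less than $128\rho$. Those walks that are $\delta$-ordered may now be unfolded by Lemma \ref{lem:exch}(a), with bounded multiplicity.

Suppose a current walk is not $\delta$-ordered. Its exposed vertices have depth less than $g_j$, so that only the edges of $\Ga_{j+1}$ contribute to their values of $N$. By Lemma \ref{lem:wrap}(a), some exposed vertex is bad. By \eqref{eq:aftercut}, the fold is not the initial one, and by \eqref{eq:notdeep}, $\Ga_j$ is deep. This can therefore happen at only one fold of the block, and the horizontal coordinates are as yet unaltered. Moreover, by Lemma \ref{lem:wrap}(b), the rising part has a vertex lower than the entire falling part, so that the initial vertex is the lowest of the whole walk.

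To such walks we apply Lemma \ref{lem:side} with $u=0$, $v=\tau$, and $W'=\wid(\zeta)$, separately for each sequence of heights. The images satisfy $e\ge\tau$, and hence $e>\tau$, because the step after the summit is vertical. For each sequence of horizontal coordinates they form a framed and $\delta$-narrow family, which we unfold by Lemma \ref{lem:exch}(b).

Every pivot takes place before the start of $\eta$. When all the folds have been treated, we delete the copy of $\eta$, which is one of at most four reflections of $\eta$. By \eqref{eq:effect}, what remains is a bridge $\xi$ with $|\xi|=|X|$. Furthermore,
\begin{equation}\label{eq:mult}
\text{the map $X\mapsto\xi$ is at most $C^rW/\wid(\zeta)$-to-one.}
\end{equation}

\subsection{Counting the images}

Let $A=2\max J$ if the start is folded, and $A=0$ otherwise, and define $A'$ similarly. Write $F(\xi)=f_{A,\rho}(\xi)f'_{A',\rho'}(\xi)$, where at a free end we replace $\rho$ or $\rho'$ by $1$. We claim that
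\begin{equation}\label{eq:F}
\phi(X)\le F(\xi).
\end{equation}

By \eqref{eq:effect}, the relative heights of the vertices of a branch are preserved, except for an initial portion lying within $2\delta$ of the fold at which the branch begins. If two edges outside that portion cross the same level, then they do so also in $\xi$. It follows that, at a plain end whose prime has span $Y$, the corresponding prime of $\xi$ has span at least $\min\{Y,\rho\}$.

At a folded start, the branch after the fold has no cut-point with depth in $(a,\rho]$, since $b\le a$. By \eqref{eq:effect} and the fact that $4\delta\le a$, the bridge $\xi$ has no cut-point with height in $(A,\rho]$. Thus $f_{A,\rho}(\xi)=1$. At a folded end, the branch before the fold has no cut-point with depth in $(c,\rho']$, since $a<c$, and similarly $f'_{A',\rho'}(\xi)=1$. This proves \eqref{eq:F}.

The span of $\xi$ lies between $56\rho$ and $(128r+4)\rho$, while $A,A'\le5\rho$. By Lemma \ref{lem:ends}, the sum over bridges with such spans satisfies
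\begin{equation}\label{eq:images}
\sum_\xi\mu^{-|\xi|}F(\xi)\le4\,\frac{U(A)U(A')}{U(\rho)U(\rho')}\,\Delta_{i,r}.
\end{equation}
Combine \eqref{eq:mult}--\eqref{eq:images}, and sum over the windows using \eqref{eq:windows}. The resulting bound is uniform in $Z$. We obtain \eqref{eq:block} on summing over $Z$ as in Section \ref{ssec:links}.

\subsection{The keys}

Suppose the group is keyed and its selected branch is deep. The next two branches after the group have scale $i$, so that the key exceeds $2^i=64\rho$. By \eqref{eq:effect}, any descent of $\xi$ by more than $2\rho$ takes place within one branch of the group, outside its altered initial portion. Conversely, a backtrack of such a branch exceeding $64\rho$ does not straddle a cut-point and does not begin in that portion, and so it survives in $\xi$. The key is therefore the backtrack of $\xi$. We take $\nu$ to be the law of the backtrack under the measure $\mu^{-|\xi|}F(\xi)$ of \eqref{eq:images}, summed over windows and normalized.

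Suppose next that the selected branch is a site $\Ga_j$, so that the group has no deep branch. The key is the difference in height between folds $j-1$ and $j$. One of these is a closed interior fold. The other is the outer fold at the start of the block, or the inner or mixed fold at its end. We carry out the unfolding in two stages.

In the first stage, we proceed as in Section \ref{ssec:unfold}, except that at folds $j-1$ and $j$ we simply pivot at the summit and mark that vertex. (If $a=0$ at an outer fold, we mark the initial vertex. If fold $j$ is mixed, it lies in the hook, and we mark the final vertex of the block.) No sideways pivots occur. After deleting $\eta$, we have a bridge with two marked cut-points, and the multiplicity is at most $C^r$. The key is the difference between the heights of the marks, to which must be added the number $a$ of the hook if fold $j$ is mixed.

Let $\sK$ be the set of all marked bridges obtained in this way with the given $i$, $r$, types, kind, and windows, \emph{as the rest of the plan and $\eta$ range over all possibilities}. In the second stage, we define a single map on $\sK$.

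Take in turn each mark at which a pivot was made. Pivot again at that mark, so that it becomes the summit. The resulting walk need not be self-avoiding. However, its rising and falling parts are self-avoiding, and near its summit it agrees with the two original branches that meet at the fold. It is therefore $\delta$-ordered: this holds by definition for the closed fold, by \eqref{eq:aftercut} for an outer fold, and by \eqref{eq:notdeep} for an inner fold, where $2\delta<c<g_j$.

For an outer fold, the rises lie in $J$. For an inner fold, the falls lie in $J'$. For the closed fold, we divide the walks into at most $Cr$ narrow families according to their rises. Unfold by Lemma \ref{lem:exch}(a), separately for each length, handedness, and time of the other mark, and erase the mark just treated.

This map from $\sK$ to bridges $\xi$ is at most $Cr$-to-one. Every fold has again undergone an operation of the form \eqref{eq:effect}, so that \eqref{eq:F} and \eqref{eq:images} remain valid. Give to each member of $\sK$ the mass $\mu^{-|\xi|}F(\xi)$ of its image. The total mass is at most $Cr$ times the right side of \eqref{eq:images}.

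Let $\nu$ be the law of the difference between the heights of the marks under this measure, summed over windows and normalized. If fold $j$ is mixed, convolve this with the law of $a$ under the normalized measure in \eqref{eq:hook}. Neither measure depends on $\zeta$ or $W$, and the proof is complete.\qed

\section{Bridges and polygons}\label{sec:bridge}

Theorem \ref{thm:bridge} requires a comparison at a fixed length. For this we unfold the entire walk without cutting it.

\begin{proposition}\label{prop:global}
For $n\ge2$, the number of $n$-step half-space walks having exactly $k$ branches of span at least $64$ is at most $C^kn^Cb_n$.
\end{proposition}

\begin{proof}
Let $W_j$ be the least power of $2$ that is at least $\wid(w[t_{j-1},n])$, and let $W_0=W_1$. Fix the $W_j$ and the scales $i_j$ for $j\le k$. There are at most $C^{k+L}$ choices for these.

We unfold folds $1,\dots,k-1$ in order. When fold $j$ is reached, the current walk is a half-space walk with summit time $t_j$. Let $\ell_j$ be the multiple of $\rho_j$ whose depth lies in $(3\rho_j,4\rho_j]$, heights being measured from the initial vertex. Let $v_j$ be the last time before $t_j$ at height $\ell_j$, and set $v_0=0$. We shall arrange that, when fold $j$ is reached,
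\begin{equation}\label{eq:ind}
e(w)\ge v_{j-1},\qquad\wid(w[v_{j-1},n])\le2W_{j-1}.
\end{equation}
For $j\ge2$, we have by \eqref{eq:effect} that $v_{j-1}$ is the last time of the whole walk at height $\ell_{j-1}$. This level is a multiple of $\rho_{j-1}$ with depth at most $132\rho_{j-1}$. Given the current heights, there are thus boundedly many possible values of $v_{j-1}$.

The walk $w[v_j,n]$ is a copy of the corresponding part of the original, and its width lies between $\frac12W_{j+1}$ and $W_j$. Apply Lemma \ref{lem:side} with $u=v_{j-1}$ and $v=v_j$. With multiplicity at most $CW_{j-1}/W_{j+1}$, we obtain that $e\ge v_j$.

Suppose $v_j\le e<t_j$. Then the step into the summit is to the left. To see this, add to $w[e,t_j]$ a rightward ray at its start and an upward ray at its end. This curve has depth at most $4\rho_j$. The falling part avoids the curve, and descends below it. If the step into the summit were to the right, the falling part would be joined also to the points just to the right of the upward ray. This is impossible, since these points are joined to the region below the curve by a path that crosses the curve exactly once.

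To the walks with $e<t_j$, apply once the injection $\Theta$ from the proof of Lemma \ref{lem:side}, with $v=t_j$. This reverses the step into the summit, does not decrease $e$, and at most doubles the width of $w[v_j,n]$. By the last paragraph, we now have $e>t_j$. We divide the walks into boundedly many $\rho_j$-narrow classes according to their falls, and unfold by Lemma \ref{lem:exch}(b), separately for each sequence of horizontal coordinates. Then \eqref{eq:ind} holds at the next fold.

The product of the multiplicities is at most $C^kn^2$. There remain at most $63$ folds. We pivot at these and record their times, at the cost of a further factor $n^C$. The result is an $n$-step bridge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}]
Split an $n$-step SAW into two half-space walks as in \eqref{eq:split}. By Proposition \ref{prop:main}, there is a constant $C_2$ such that the pairs in which either walk has more than $C_2\log n$ branches of span at least $64$ number at most $\frac12\mu^n$. Apply Proposition \ref{prop:global} to the other pairs. Since $\si_n\ge\mu^n$ and $b_lb_m\le b_{l+m}$,
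\[
\tfrac12\mu^n\le n^C\sum_{m=0}^nb_{n-m}b_{m+1}\le(n+1)n^Cb_{n+1}.
\]
This proves the claim for bridges.

By \cite[Thm 3.2.4]{ms}, there is a constant $c_0>0$ such that the number of $(2m+1)$-step SAWs on $\ZZ^2$ from the origin to a given neighbour is at least $c_0m^{-4}b_m^2$, for $m\ge1$. Each such SAW closes to a polygon with $2m+2$ edges, and each polygon arises at most $2(2m+2)$ times. The claim for polygons follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APPP}
E.~Arik\"ok, C.~Panagiotis, N.~Pischke, and T.~Powell, \emph{Quantitative sub-ballisticity of self-avoiding walk on $\ZZ^d$}, arXiv:2610.40520 (2026).

\bibitem{DGHM}
H.~Duminil-Copin, S.~Ganguly, A.~Hammond, and I.~Manolescu, \emph{Bounding the number of self-avoiding walks: Hammersley--Welsh with polygon insertion}, Ann. Probab. \textbf{48} (2020), 1644--1692.

\bibitem{DH}
H.~Duminil-Copin and A.~Hammond, \emph{Self-avoiding walk is sub-ballistic}, Comm. Math. Phys. \textbf{324} (2013), 401--423.

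\bibitem{Gri}
G.~R. Grimmett, \emph{SAWs, trails, kites, patterns}, arXiv:2611.00816 (2026).

\bibitem{HW}
J.~M. Hammersley and D.~J.~A. Welsh, \emph{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. Oxford \textbf{13} (1962), 108--110.

\bibitem{Hut}
T.~Hutchcroft, \emph{The Hammersley--Welsh bound for self-avoiding walk revisited}, Electron. Commun. Probab. \textbf{23} (2018), paper no.~5.

\bibitem{Kes}
H.~Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{Lu}
Z.~Lu, \emph{A power improvement of the Hammersley--Welsh bound for square-lattice self-avoiding walks}, arXiv:2612.12470 (2026).

\bibitem{ms}
N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston, 1993.

\bibitem{MSo}
N.~Madras and A.~D. Sokal, \emph{The pivot algorithm: a highly efficient Monte Carlo method for the self-avoiding walk}, J. Stat. Phys. \textbf{50} (1988), 109--186.

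\bibitem{Nien}
B.~Nienhuis, \emph{Exact critical point and critical exponents of $O(n)$ models in two dimensions}, Phys. Rev. Lett. \textbf{49} (1982), 1062--1065.

\bibitem{OAI}
OpenAI, \emph{Mass and covering exponents for fixed-length honeycomb walks}, preprint (2026), github.com/openai/math.

\bibitem{RS}
D.~Randall and A.~Sinclair, \emph{Self-testing algorithms for self-avoiding walks}, J. Math. Phys. \textbf{41} (2000), 1570--1584.

\end{thebibliography}

\end{document}
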